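# Maintaining a uniform random spanning tree under edge deletions in almost-linear time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a uniformly random spanning tree of an unweighted graph with $m$ edges can be maintained, explicitly and with exactly the right distribution, through any sequence of edge deletions in $m^{1+o(1)}$ total expected time. One can therefore sample from all $m$ graphs in the sequence within the time bound that Schild's algorithm achieves for one of them. To our knowledge, nothing better than resampling from scratch had been published for general graphs.

The algorithm repairs the tree inside a growing sequence of minors, and uses sparse electrical potentials to decide when it may stop. Its analysis rests on an online localization theorem. In whatever order the edges of a graph are deleted, the normalized electrical flows that bypass them have squared $\ell_1$ norms summing to $m^{1+o(1)}$.

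## 1 Introduction

This paper is about keeping a random spanning tree random while its graph changes:

> An undirected graph loses its edges one at a time. After each deletion, update a stored tree $T$ so that it is a uniformly random spanning tree of the graph that remains.

A spanning tree of a disconnected graph means a spanning tree of each component. When a tree edge is deleted, a random replacement edge does not in general restore the uniform distribution. Three lines of work bear on the problem:

- **Static samplers.** The random walk algorithms of Aldous, Broder and Wilson were accelerated in [KM09, MST15]. Schild [S18] then gave an exact sampler running in $m^{1+o(1)}$ time. Basis exchange walks give approximate samples in $\tilde O(m)$ time [ALOVV21], and further samples from the same graph in $\tilde O(n)$ time each [ALV22]. Resampling after every lost tree edge takes quadratic total time on sparse graphs.
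- **Couplings and dynamic sampling.** By the work of Feder and Mihail [FM92], some coupling repairs the tree with one replacement edge. The proof is not constructive, and finding explicit monotone couplings is a known problem (see [L14]). Dynamic samplers exist for spin systems with weak interactions or spatial mixing [FVY19, FGY22].
- **Dynamic electrical networks.** Effective resistances, which are the edge marginals of a random tree, can be approximated in sublinear update time [DGGP19]. Recent work achieves near-quadratic total time for partially dynamic graphs [GKPZZ26a] and almost-linear total time under insertions [GKPZZ26b]. These structures return estimates and do not maintain a sample.

We solve the problem for every unweighted graph, in time that is optimal up to a subpolynomial factor.

**Theorem 1.1.** *Let $G$ be a simple unweighted graph with $m$ edges and no isolated vertices. Fix any order in which its edges are deleted. There is a randomized algorithm that learns the deletions one at a time and stores an explicit edge set $T$ with the following guarantees:*

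- *(Exactness) At every time, $T$ is a uniformly random spanning tree of the current graph.*
- *(Runtime) The expected total time, including initialization and all changes to $T$, is $m^{1+o(1)}$.*

The order may not depend on the algorithm's coins. Running $O(\epsilon^{-2}\log m)$ independent copies and counting how many contain each edge gives the following, by Hoeffding's inequality.

**Corollary 1.2.** *Under edge deletions, one can explicitly maintain additive $\epsilon$-approximations to the effective resistances of all edges in $m^{1+o(1)}\epsilon^{-2}$ expected total time. All estimates are correct with high probability.*

We do not handle weights or online insertions. Insertions known in advance can be handled by running the algorithm backwards.

### 1.1 Other contributions

Schild, Rao and Srivastava [SRS18] showed that electrical flows are *localized*, and Gurel-Gurevich, Nachmias and Sachdeva [GNS26] obtained the sharp bound. In a fixed graph, the unit electrical flows between the endpoints of the edges have squared $\ell_1$ norms summing to $\tilde O(m)$. So few edges have long flows at any one time. An adversary, however, may delete one of those few edges at every step. We show that this gains almost nothing.

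**Theorem 1.3 (Online localization).** *Let $e_1,\dots,e_m$ be any ordering of the edges of an unweighted graph. Let $H_i$ consist of $e_{i+1},\dots,e_m$. When the endpoints of $e_i$ are connected in $H_i$, let $u_i$ be the unit electrical flow between them in $H_i$, and let $R_i$ be its energy. Then, summing over these $i$,*
$$\sum_i \frac{\|u_i\|_1^2}{1+R_i}\le m^{1+o(1)}.$$

The vectors $(u_i-\mathbf 1_{e_i})/\sqrt{1+R_i}$ form a Gram–Schmidt basis of the cycle space. The theorem says that every such basis is almost sparse on average. Monotonicity of the updates is necessary: an edge between opposite corners of a square grid contributes $\tilde\Omega(m)$ each time it is inserted and deleted.

## 2 Algorithm Overview

Suppose that the deleted edge $e=\{s,t\}$ is in $T$ and is not a bridge. Let $H$ be the new graph and $R=\mathrm{Reff}_H(s,t)$. We hold a uniformly random forest $F=T-e$ separating $s$ from $t$, and we need a uniformly random tree of $H$. There are $R$ times as many such forests as trees. If each forest carries one unit of mass, each tree must receive exactly $R$ units.

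### 2.1 Resampling in minors

As in the partial sampling of [MST15, S18], we freeze $F$ outside a small edge set $S$ and resample in the resulting minor. On its own this is biased, since the $s$–$t$ resistance of the minor depends on the frozen edges.

**Key Idea 2.1.** *A potential whose gradient is supported on $S$ certifies a lower bound $\rho$ on this resistance that holds for every configuration of frozen edges.*

We can therefore deliver exactly $\rho$ units to every tree without leaving the minor. The remaining mass moves on to a larger set $S$ with a better bound. Delivering mass in layers under increasing lower bounds is familiar from Bernoulli factories [NP05].

A greedy algorithm finds a potential with $B$ nonzero gradients and $R-\rho\le m^{o(1)}\|u\|_1^2/B$, where $u$ is the electrical flow. Each doubling of $B$ then has expected cost $m^{o(1)}\|u\|_1^2/(1+R)$, and Theorem 1.3 bounds the total.

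### 2.2 Proving online localization

We reduce Theorem 1.3 to a statement about random walks killed according to a vertex mass $\nu$. The quantity to bound compares where the walks from the two ends of the deleted edge are killed.

We first prune small vertex sets that trap the walk. Deletions inside these sets are handled by recursion on fewer vertices. The rest of the graph has only a few slow modes, and their total contribution is bounded by a monotone trace. What remains either has small amplitude or is large on few vertices.

**Key Idea 2.2.** *Apart from a low-rank term, every contribution can be passed to an instance with far fewer vertices or far stronger killing. The loss is subpolynomial in the progress made.*

## 3 Preliminaries

**Graphs and potentials.** For an edge $e=\{x,y\}$ with a fixed orientation, let $b_e=\mathbf 1_x-\mathbf 1_y$ and $\nabla_ef=b_e^Tf$. The Laplacian is $L=\sum_ec_eb_eb_e^T$, where $c_e$ is the conductance of $e$. For a vertex set $C$, let $\partial C$ be its set of boundary edges, and write $d(C)=\sum_{v\in C}d(v)$ for a vector $d$.

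Given $s$ and $t$, put $b=\mathbf 1_s-\mathbf 1_t$ and
$$\Psi(\phi)=2b^T\phi-\phi^TL\phi.$$
The Dirichlet principle says that $\mathrm{Reff}(s,t)=\sup_\phi\Psi(\phi)$. If $s$ and $t$ are connected, the supremum is attained at $L^+b$.

**Spanning trees.** Let $s,t$ be connected in an unweighted multigraph $H$, and let $e$ be a new edge joining them. Let $\mathcal T$ be the set of spanning trees of $H$. Let $\mathcal F$ be the set of forests $F\subseteq E(H)$ for which $F+e$ is a spanning tree of $H+e$. Kirchhoff's formula is
$$|\mathcal F|=\mathrm{Reff}_H(s,t)\,|\mathcal T|.\tag{1}$$

**Algorithmic tools.** We assume unit-cost real arithmetic and uniform random reals. We use link-cut trees [ST83] and three further results.

**Theorem 3.1 ([S18]).** *In a graph with $m$ edges and ratio $\beta$ between the largest and smallest weights, an exact weighted random spanning tree can be sampled in $m^{1+o(1)}\beta^{o(1)}$ expected time.*

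**Theorem 3.2 ([CGLNPS20]).** *Laplacian systems with polynomially bounded weights can be solved to relative error $\epsilon$ in the energy norm, deterministically, in $m^{1+o(1)}\log(1/\epsilon)$ time.*

**Theorem 3.3 (Expander hierarchy, [GRST21, Theorem 1.1 and Corollary 1.2]).** *For an unweighted graph under edge deletions, one can explicitly and deterministically maintain a sequence of $m^{o(1)}$ successive contractions of the graph, ending in an edgeless graph, in $m^{1+o(1)}$ total time. Call the vertex sets represented by their vertices clusters. The tree of clusters, with capacity $|\partial C|$ above $C$, is a tree flow sparsifier of quality $\gamma=m^{o(1)}$.*

In particular, we can test connectivity and list the clusters containing a vertex in $m^{o(1)}$ time. We can read off $|\partial C|$, and list $\partial C$ in $|\partial C|m^{o(1)}$ time. Finally, if a demand $d$ satisfies $|d(C)|\le\theta|\partial C|$ for all clusters, then it can be routed with congestion $\gamma\theta$, so
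$$|d^Tf|\le\gamma\theta\,\|\nabla f\|_1\quad\text{for every }f.\tag{2}$$

## 4 Structure of the Paper and the Proof of Theorem 1.1

This section derives Theorem 1.1 from Theorem 1.3 and two lemmas. The lemmas are proved in Sections 5 and 6, and Theorem 1.3 in Sections 7 and 8.

Throughout Sections 4–6, $H$ is the graph just after the deletion of $e=\{s,t\}$. When $s$ and $t$ are connected in $H$, $u$ is the unit electrical flow between them and $R$ is its energy.

### 4.1 Repairing the tree

**Definition 4.1.** A *certified chain* consists of sets $S_1\subseteq\dots\subseteq S_\ell=E(H)$ and numbers $0=\rho_0\le\rho_1\le\dots\le\rho_\ell=R$. For each $k$, there must be a potential $\phi$ with $\nabla\phi$ supported on $S_k$ and $\Psi(\phi)\ge\rho_k$.

Given such a chain and $F\in\mathcal F$, the following procedure runs for $k=1,2,\dots$ until it accepts.

> **Round$(k)$**
> 1. Form the minor $M_k$ with edge set $S_k$ by contracting $F\setminus S_k$ and deleting the other edges outside $S_k$.
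> 2. Let $R_k=\mathrm{Reff}_{M_k}(s,t)$. If $k=\ell$, accept. Otherwise accept with probability $(\rho_k-\rho_{k-1})/(R_k-\rho_{k-1})$, taken to be $0$ if $\rho_k=\rho_{k-1}$ or $R_k=\infty$.
> 3. On acceptance, output $F\setminus S_k$ together with a uniformly random spanning tree of $M_k$.

**Lemma 4.2.** *Fix a certified chain and let $F$ be uniform in $\mathcal F$.*

- *(Exactness) The output is uniform in $\mathcal T$.*
- *(Stopping) Round $k$ is reached with probability $1-\rho_{k-1}/R$.*
- *(Runtime) Suppose $F$ is stored in a link-cut tree and $\rho_1,\dots,\rho_{\ell-1}$ are multiples of $1/m$. Then round $k$ takes $(1+|S_k|)m^{o(1)}$ expected time.*

### 4.2 Finding certificates

**Lemma 4.3.** *Given the hierarchy for $H$ and a budget $B\ge1$, a deterministic algorithm* SparsePotential$(B)$ *returns an edge set $S$ and a number $\rho$ with these properties:*

- *(Certificate) $|S|\le B$, and $\rho=\Psi(\phi)$ for some $\phi$ with $\nabla\phi$ supported on $S$.*
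- *(Accuracy) $R-\rho\le2\gamma^2\|u\|_1^2/B$.*
- *(Runtime) It takes $Bm^{o(1)}$ time.*

### 4.3 The algorithm

We initialize $T$ by Theorem 3.1 and set $\ell=\lceil\log_2m\rceil+1$.

> **Delete$(e)$**
> 1. Remove $e$ from the graph and update the hierarchy. If $e\notin T$, return.
> 2. Remove $e$ from $T$. If $s$ and $t$ are now disconnected in the graph, return.
> 3. Set $F\gets T$, $S_0\gets\emptyset$ and $\rho_0\gets0$. For $k=1,\dots,\ell$:
>    - If $k=\ell$, set $S_k\gets E(H)$. Otherwise compute $(S,\rho)\gets$ SparsePotential$(2^k)$, and set $S_k\gets S_{k-1}\cup S$ and $\rho_k\gets\max(\rho_{k-1},\lfloor m\rho\rfloor/m)$.
>    - Run Round$(k)$. If it accepts, update $T$ to its output and return.

**Proof of Theorem 1.1.**

**Exactness.** Assume that $T$ is uniform before the deletion. The case of a bridge is immediate. Otherwise, $T$ is uniform in $\mathcal T$ given $e\notin T$, and $T-e$ is uniform in $\mathcal F$ given $e\in T$. The sets $S_k$ and numbers $\rho_k$, completed by $\rho_\ell=R$, form a certified chain that depends only on the deletion sequence. Lemma 4.2 finishes the induction.

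**Runtime.** By (1), Step 3 is reached with probability $R/(1+R)$. Iteration $k$ is therefore reached with probability $(R-\rho_{k-1})/(1+R)$. It costs $2^km^{o(1)}$ in expectation, since $|S_k|\le2^{k+1}$. For $k\ge2$, Lemma 4.3 gives
$$R-\rho_{k-1}\le 4\gamma^2\|u\|_1^2\,2^{-k}+1/m.$$
So Step 3 has expected cost $m^{o(1)}\bigl(1+\|u\|_1^2/(1+R)\bigr)$. By Theorem 1.3, these costs sum to $m^{1+o(1)}$. Theorems 3.1 and 3.3 bound the remaining work. ∎

## 5 Resampling in nested minors

**Proof of Lemma 4.2.**

**The probabilities are valid.** The potential certifying $\rho_k$ is constant across every edge outside $S_k$. It therefore descends to $M_k$ with the same value of $\Psi$. Hence $R_k\ge\rho_k$ for every $F$.

**Blocks.** Fix $k$. For $X\subseteq E(H)\setminus S_k$, let $\mathcal T_X$ and $\mathcal F_X$ consist of the trees and forests whose part outside $S_k$ is $X$. The minor $M_k$ depends only on $X$.

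If $\mathcal T_X$ is empty and $F\in\mathcal F_X$, then no edge of $S_k$ joins the components of $s$ and $t$ in $F$. In this case $R_k=\infty$ and round $k$ does not accept. Otherwise $\mathcal T_X$ corresponds to the spanning trees of $M_k$. Applying (1) in the minor gives $|\mathcal F_X|=R_k|\mathcal T_X|$; both sides vanish if $s$ and $t$ have been identified.

**Exactness and stopping.** Give every forest one unit of mass. We show by induction that every tree receives exactly $\rho_k$ units during the first $k$ rounds.

An output of an earlier round agrees with its input outside $S_k$, because the sets are nested. So the mass that has already left $\mathcal F_X$ is precisely the mass received by $\mathcal T_X$, namely $\rho_{k-1}|\mathcal T_X|$. If $\mathcal T_X\ne\emptyset$, the mass of $\mathcal F_X$ entering round $k$ is
$$(R_k-\rho_{k-1})\,|\mathcal T_X|.$$
The round accepts $(\rho_k-\rho_{k-1})|\mathcal T_X|$ of it and spreads this evenly over $\mathcal T_X$. This also holds for $k=\ell$, where $R_\ell=\rho_\ell=R$. The induction is complete. Both guarantees follow because the total mass is $R|\mathcal T|$.

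**Runtime.** To build $M_k$, temporarily cut the edges of $F\cap S_k$ in the link-cut tree. Then find the components of $s$, $t$ and the endpoints of $S_k$. The other vertices of $M_k$ are isolated and can be ignored. Step 3 is Theorem 3.1, with multiplicities as weights.

For Step 2 we use Propp's trick, as in [S18]. Suppose that $k<\ell$, $R_k<\infty$ and $\rho_k>\rho_{k-1}$. Draw $U$ uniformly from $(0,1]$ and accept exactly when
$$R_k\le\rho_{k-1}+(\rho_k-\rho_{k-1})/U.$$
The right side has density at most $m$. For $j=1,2,\dots$, compute $R_k$ to additive error $2^{-j}/m$ by Theorem 3.2, until the comparison is decided. It remains undecided after attempt $j$ with probability $O(2^{-j})$. The expected cost is thus $(1+|S_k|)m^{o(1)}$. ∎

## 6 Computing sparse potentials

The algorithm is relaxed greedy approximation [J92], applied to the indicator vectors of clusters. Cut toggling was used for solving Laplacian systems in [HJPW23].

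> **SparsePotential$(B)$.** Start with $\phi=0$, $S=\emptyset$ and $w=0$, and repeat:
> 1. Let $d=b-L\phi$. Among clusters with nonempty boundary, choose $C$ maximizing $\theta=|d(C)|/|\partial C|$.
> 2. If $\theta=0$ or $w+|\partial C|>B$, return $(S,\Psi(\phi))$.
> 3. Add $(d(C)/|\partial C|)\mathbf 1_C$ to $\phi$, add $\partial C$ to $S$, and add $|\partial C|$ to $w$.
> 4. Multiply $\phi$ by $b^T\phi/\phi^TL\phi$.

**Proof of Lemma 4.3.** The certificate guarantee holds by construction.

**Accuracy.** Let $g=R-\Psi(\phi)$ and $A=\gamma^2\|u\|_1^2$. Step 4 maximizes $\Psi$ over the multiples of $\phi$. It therefore ensures that $\Psi(\phi)=b^T\phi$ at the start of every iteration. Since $d$ sums to zero on each component, (2) gives
$$g=R-b^T\phi=d^TL^+b\le\theta\sqrt A.$$
If $\theta=0$, we are done.

Step 3 increases $\Psi$ by $\theta^2|\partial C|\ge g^2|\partial C|/A$. So each iteration increases $1/g$ by at least $|\partial C|/A$, which gives $gw\le A$ throughout. The increase in $\Psi$ from a step cannot exceed $g$. Applying this to the step that was not taken gives $g|\partial C|\le A$. Adding the two bounds yields $gB\le2A$ on return.

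**Runtime.** Write $\phi=\alpha\psi$, so that Step 4 changes only $\alpha$. Maintain $b^T\psi$, $\psi^TL\psi$, and the nonzero values $(L\psi)(C)$.

Step 3 changes $L\psi$ only at the endpoints of $\partial C$, and so changes $|\partial C|m^{o(1)}$ stored values. For a cluster containing neither $s$ nor $t$, we have $|d(C)|=|\alpha|\,|(L\psi)(C)|$. Keep these clusters in a heap keyed by $|(L\psi)(C)|/|\partial C|$, and inspect the other $m^{o(1)}$ clusters directly. The total time is $Bm^{o(1)}$. ∎

## 7 Localization reduction

**Definition 7.1.** A *deletion network* has a vertex set $V$ and an ordered list of edges $e_i=\{s_i,t_i\}$, $1\le i\le M$, with conductances $c_i\in(0,1]$. Parallel edges are allowed. The edges *present at time $i$* are $e_i,\dots,e_M$, and $L_i$ is their Laplacian.

A *mass* is a positive function $\nu$ on $V$, also viewed as a diagonal matrix, with total $|\nu|$. Writing $b_i=b_{e_i}$, define
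$$D_i(\nu)=\|\nu(L_i+\nu)^{-1}b_i\|_1,\qquad J(\nu)=\sum_ic_iD_i(\nu)^2.$$

Inequalities between functions are pointwise. The matrix $(L_i+\nu)^{-1}$ is entrywise nonnegative and maps the vector $\nu$ to $\mathbf 1$. By duality,
$$D_i(\nu)=\max\{|b_i^Tg|:\ |(L_i+\nu)g|\le\nu\}.\tag{3}$$
Every feasible $g$ satisfies $|g|\le1$ and $|L_ig|\le2\nu$. It is also feasible for every larger mass. Hence $D_i(\nu)\le2$, and $J$ is nondecreasing in $\nu$.

**Lemma 7.2.** *For every $\epsilon>0$ and all sufficiently large $N$, the following holds. In a deletion network with at most $N$ vertices and $N$ edges, every mass $\nu\ge N^{-4}$ satisfies $J(\nu)\le N^\epsilon|\nu|$.*

**Proof of Theorem 1.3 given Lemma 7.2.** Discard isolated vertices, so that there are $n\le2m$ vertices.

**Splitting edges.** Let $k=\lceil\log_2(4n)\rceil$. Replace each edge by parallel copies with conductances $2^{-1},2^{-2},\dots,2^{-k},2^{-k}$, deleted consecutively in this order. This gives a deletion network with $N=m(k+1)$ edges. At a given time of this network, write $\|f\|_{\mathrm{TV}}=\sum c_e|\nabla_ef|$, summing over the present edges.

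Consider an original edge whose bypassing flow is $u$, with energy $R\le n-1$. At some time its remaining conductance $w$ lies in $\bigl(\frac1{2(1+R)},\frac1{1+R}\bigr]$, and the next copy has conductance $w/2$. At that time the other edges carry the flow $u/(1+wR)$, and $1+wR\le2$. So it suffices to bound $16\sum_ic_i\|L_i^+b_i\|_{\mathrm{TV}}^2$.

**A gradient estimate.** This step is the entropy estimate behind static localization (compare [GNS26]). Fix $i$. For $q\le1$, put $\nu_q=q\deg$, using the original degrees, and $\Gamma_q=(L_i+\nu_q)^{-1}$.

Let $f=\Gamma_q\mathbf 1_v$ and $\tilde f=f+1/(qm)$. Then $\nu_qf$ is a probability vector, $0\le f\le1/q$, and $\sum_x\deg(x)\tilde f(x)=3/q$. Moreover,
$$\sum_ec_e\nabla_e\tilde f\;\nabla_e\ln\tilde f=(\mathbf 1_v-\nu_qf)^T\ln\tilde f\le\ln(1+m).$$
Using $(x-y)^2\le(x+y)(x-y)\ln(x/y)$ and Cauchy–Schwarz, we obtain
$$\|\Gamma_q\mathbf 1_v\|_{\mathrm{TV}}\le\sqrt{3\ln(1+m)/q}.$$

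**Summing over scales.** Since $\Gamma_{q/2}-\Gamma_q=\frac12\Gamma_{q/2}\nu_q\Gamma_q$, it follows that
$$\|(\Gamma_{q/2}-\Gamma_q)b_i\|_{\mathrm{TV}}\le O(\sqrt{\log m})\,q^{-1/2}D_i(\nu_q).$$
Also $\|\Gamma_1b_i\|_{\mathrm{TV}}=O(\sqrt{\log m})$.

Halve $q$ from $1$ until $q\le m^{-3}$. The remainder $L_i^+b_i-\Gamma_qb_i$ is a potential for the demand $d=\nu_q\Gamma_qb_i$. By the maximum principle, $\|\Gamma_qb_i\|_\infty\le b_i^T\Gamma_qb_i\le1/c_i\le8n$. So $\|d\|_1\le16qmn$. Electrical flows are acyclic, so the remainder has TV norm at most $n\|d\|_1=O(1)$. Consequently
$$\sum_ic_i\|L_i^+b_i\|_{\mathrm{TV}}^2\le O(\log^2m)\Bigl(m+\sum_qJ(\nu_q)/q\Bigr).$$
There are $O(\log m)$ values of $q$, and $|\nu_q|=2qm$. Lemma 7.2 bounds the right side by $m^{1+o(1)}$. ∎

## 8 Bounding killed walks under deletions

We now prove Lemma 7.2. Fix $\delta>0$ with $1/\delta$ an integer, take $N$ large in terms of $\delta$, and set
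$$K=N^\delta,\qquad\lambda=N^{-\delta^2},\qquad\Lambda=16\lambda^{-2},\qquad r=\delta^{-2}.$$
The symbol $\lesssim$ hides factors $(\log N)^{O_\delta(1)}$.

For $n\le N$ and $q\ge N^{-4}$, let $W(n,q)$ be the supremum of $J(\nu)/|\nu|$ over networks with at most $n$ vertices and $N$ edges, and over masses $\nu\ge q$. We have
$$W(n,q)=0\ \text{ if }n<2,\qquad W(n,q)\le4\ \text{ if }q\ge N.\tag{4}$$

Fix a network with $n$ vertices and a mass $\nu\ge q$. Adding $|\nu|/n$ at every vertex doubles $|\nu|$ and does not decrease $J$. We may therefore assume that
$$\nu\ge|\nu|/(2n).\tag{5}$$
Let $g_i$ attain the maximum in (3), and write $\mathcal E_i(f)=f^T(L_i+\nu)f$.

### 8.1 Two tools

The first tool is how we recurse. It is proved in Appendix A. Given edge lengths $\ell_e\ge0$, let $d_i(v)$ be the distance from $s_i$ to $v$ along edges present at time $i$. Let $\mathrm{Ball}_i(x)=\{v:d_i(v)\le x\}$.

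**Lemma 8.1 (Restriction).** *Fix lengths $\ell$, a mass $\mu\ge q'\ge N^{-4}$, and a set $I$ of times. Suppose that each $i\in I$ has a function $f_i$ satisfying:*

- *(Growth) $|f_i|\le1+d_i$ everywhere.*
- *(Source) $|L_if_i|\le\mu$ on $\mathrm{Ball}_i(1)$.*
- *(Size) $|\mathrm{Ball}_i(1)|\le n'$.*

*Then*
$$\sum_{i\in I}c_i(b_i^Tf_i)^2\lesssim\bigl(1+W(n',q')\bigr)\Bigl(|\mu|+\sum_ec_e\ell_e^2\Bigr).$$

The second tool is the Rademacher–Menshov inequality.

**Lemma 8.2.** *Let $k\le N$. Suppose that vectors $x_1,\dots,x_k$ and numbers $\Phi_1,\dots,\Phi_k$ satisfy $\|x_i-x_j\|^2\le\Phi_i-\Phi_j$ for $i\le j$. Then, with the maximum taken coordinatewise,*
$$\bigl\|\max_i|x_i-x_k|\bigr\|^2\le(1+\log_2N)^2(\Phi_1-\Phi_k).$$

*Proof.* Use dyadic intervals aligned at $k$. Each $x_i-x_k$ is a sum of increments over such intervals, at most one of each length. For a fixed length, the squared norms of the increments sum to at most $\Phi_1-\Phi_k$. Apply Cauchy–Schwarz in each coordinate. ∎

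We apply this to currents. For a mass $\mu$, let $j_i^\mu(f)$ be the vector with coordinate $\sqrt{c_e}\nabla_ef$ at each edge present at time $i$, coordinate $0$ at each absent edge, and coordinate $\sqrt{\mu(v)}f(v)$ at each vertex.

Suppose $f_i=(L_i+\mu)^{-1}x$ for a fixed source $x$. For $i\le k$ and any $f$, we have $\langle j_i^\mu(f),j_k^\mu(f_k)\rangle=f^Tx$, which does not depend on $k$. Therefore
$$j_i^\mu(f_i)\text{ is the orthogonal projection of }j_k^\mu(f_k)\text{ onto }\{j_i^\mu(f):f\in\mathbb R^V\}.\tag{6}$$
In particular, these currents satisfy the hypothesis of Lemma 8.2 with $\Phi_i=-\|j_i^\mu(f_i)\|^2$.

### 8.2 Pruning traps

This step is an electrical analogue of expander pruning [SW19]. Given a time $i$ and a set $U\subseteq V$, let $h$ minimize
$$h^TL_ih+\sum_v\nu(v)(1-h(v))^2\quad\text{subject to }h|_U=0.$$
Let $\Phi$ be the minimum value, and put $\omega=\nu-(L_i+\nu)h$. Then $0\le h\le1$ and $0\le\Phi\le|\nu|$. The function $\omega$ is nonnegative, is supported on $U$, and has total at most $|\nu|$.

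A *trap* is a function $\chi:V\to[0,1]$ with
$$|\operatorname{supp}\chi|\le n/K\quad\text{and}\quad\mathcal E_i(\chi)<\Lambda\,\omega(\{\chi=1\}).$$

Start with $U=V$ and go through the times in order. At each time, while a trap exists, remove $\{\chi>1/2\}$ from $U$ and recompute $h$ and $\omega$. Each removal shrinks $U$, so this terminates. Let $U_i,h_i,\omega_i,\Phi_i$ be the values when time $i$ is finished.

**Lemma 8.3.** *The pruning process has the following properties:*

- *(Orthogonality) $\|j_i^\nu(h_i)-j_k^\nu(h_k)\|^2=\Phi_i-\Phi_k$ for $i\le k$.*
- *(No traps) If $f\ge0$ has at most $n/K$ nonzero entries, then $\sum_v\omega_i(v)f(v)^2\le\lambda^2\mathcal E_i(f)$.*
- *(Pruned times) $\displaystyle\sum_{i:\,s_i\notin U_i}c_iD_i(\nu)^2\lesssim\lambda^{-4}\bigl(1+W(n/K,q)\bigr)|\nu|$.*

*Proof.*

**Orthogonality.** The function $h_i$ is feasible at time $k$, where its objective value is $\Phi_k+\mathcal E_k(h_i-h_k)$. Adding its energy on $e_i,\dots,e_{k-1}$ gives $\Phi_i$. This is the stated identity.

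**No traps.** We use Maz'ya's truncation argument. For $k\in\mathbb Z$, let $\chi_k=\min\bigl(1,(2^{1-k}f-1)_+\bigr)$. Then $f=\sum_k2^{k-1}\chi_k$. The summands are nonnegative, and their gradients on each edge have a common sign. So $\sum_k4^{k-1}\mathcal E_i(\chi_k)\le\mathcal E_i(f)$. No $\chi_k$ is a trap, and hence
$$\sum_v\omega_i(v)f(v)^2\le\sum_k4^{k+1}\omega_i(\{f\ge2^k\})\le\frac{16}{\Lambda}\mathcal E_i(f).$$

**Pruned times.** Suppose a trap $\chi$ is removed at time $i$, and let $\psi=(2\chi-1)_+$. After the removal, $h+x\psi$ is feasible for every real $x$. Its objective value is $\Phi-2x\,\omega^T\psi+x^2\mathcal E_i(\psi)$. Optimizing over $x$ shows that $\Phi$ drops by at least
$$\frac{(\omega^T\psi)^2}{\mathcal E_i(\psi)}\ge\frac{\mathcal E_i(\chi)}{4\Lambda^2}.$$
Since $\Phi$ never increases, the energies of all removed traps sum to at most $4\Lambda^2|\nu|$.

Let $\ell_e=2\max|\nabla_e\chi|$, where the maximum is over traps removed while $e$ is present, and is $0$ if there are none. Then $\sum_ec_e\ell_e^2\le16\Lambda^2|\nu|$. If $s_i\notin U_i$, some trap removed by time $i$ has $\chi(s_i)>1/2$. That trap is positive on $\mathrm{Ball}_i(1)$, so the ball has at most $n/K$ vertices. Apply Lemma 8.1 with $f_i=g_i$ and $\mu=2\nu$. ∎

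### 8.3 Epochs and the low-rank part

Greedily divide time into maximal intervals $[i_0,i_1]$ with
$$\Delta:=\Phi_{i_0}-\Phi_{i_1}\le\lambda|\nu|.$$
Call these *epochs*. There are at most $2/\lambda$ of them, and their values of $\Delta$ sum to at most $|\nu|$. For $i$ in an epoch, define
$$h=h_{i_0},\qquad\kappa=\omega_{i_1}/\lambda,\qquad\Gamma_i=(L_i+\nu+\kappa)^{-1},\qquad P_i=\Gamma_i\kappa.$$

We have $|\kappa|\le|\nu|/\lambda$. Also $\kappa h=\kappa h_{i_1}=0$, because $\kappa$ is supported on $U_{i_1}\subseteq U_{i_0}$. The matrix $P_i$ is nonnegative and $P_i\mathbf 1\le\mathbf 1$. It acts as a positive semidefinite contraction on $L^2(\kappa)$, whose norm we write as $\|\cdot\|_\kappa$.

Since $\mathcal E_{i_1}\le\mathcal E_i$, Lemma 8.3 gives
$$\|f\|_\kappa^2\le\lambda\,\mathcal E_i(f)\quad\text{whenever }f\ge0\text{ and }|\operatorname{supp}f|\le n/K.\tag{7}$$

We split $g_i=f_i+P_i^{r+1}g_i$ and treat the second term first. That expansion of small sets forces few slow modes is the principle behind [ABS10].

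**Lemma 8.4.** *Summing over all times, $\sum_ic_i(b_i^TP_i^{r+1}g_i)^2\le10K\lambda^{-2}|\nu|$.*

*Proof.*

**Trace bound.** Fix $i$ and write $P=P_i$. For $x\in\operatorname{supp}\kappa$, let $p_{k,x}(v)=P^k(v,x)/\kappa(x)$. Taking traces on $L^2(\kappa)$, symmetry of $\kappa P^k$ gives
$$\operatorname{tr}P^{2k}=\sum_x\kappa(x)\|p_{k,x}\|_\kappa^2,\qquad\sum_v\kappa(v)p_{k,x}(v)\le1.$$

Put $\tau_x=\frac Kn\sum_vp_{k+1,x}(v)$. The rows of $P^{k+1}$ sum to at most $1$, so $\sum_x\kappa(x)\tau_x\le K$. By Markov's inequality, $\psi=(p_{k+1,x}-\tau_x)_+$ has at most $n/K$ nonzero entries. Furthermore,
$$\mathcal E_i(\psi)\le\psi^T(L_i+\nu)p_{k+1,x}=\langle\psi,\,p_{k,x}-p_{k+1,x}\rangle_\kappa\le\|\psi\|_\kappa\|p_{k,x}\|_\kappa.$$
So (7) yields $\|\psi\|_\kappa\le\lambda\|p_{k,x}\|_\kappa$.

Pointwise, $p_{k+1,x}^2\le\psi^2+2\tau_xp_{k+1,x}$. Summing with weights gives
$$\operatorname{tr}P^{2k+2}\le\lambda^2\operatorname{tr}P^{2k}+2K.$$
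As $\operatorname{tr}P^0\le N$ and $\lambda^{2r}N\le1$, we conclude that $\operatorname{tr}P^{2r}\le4K$.

**Telescoping.** Let $A_i=\kappa^{1/2}\Gamma_i\kappa^{1/2}$ and $x_i=\kappa^{1/2}\Gamma_ib_i$. The matrix $A_i$ has the same nonzero eigenvalues as $P_i$. Since $|g_i|\le1$, Cauchy–Schwarz gives
$$(b_i^TP_i^{r+1}g_i)^2\le|\kappa|\;x_i^TA_i^{2r}x_i.$$

For $i<i_1$, Sherman–Morrison gives $A_{i+1}\succeq A_i+c_ix_ix_i^T$. The function $\operatorname{tr}A^{2r+1}$ is monotone and convex on positive semidefinite matrices. Hence
$$c_ix_i^TA_i^{2r}x_i\le\operatorname{tr}A_{i+1}^{2r+1}-\operatorname{tr}A_i^{2r+1}.$$
These terms sum to at most $4K$. The term for $i=i_1$ is at most $c_i\|x_i\|^2\le c_ib_i^T\Gamma_ib_i\le1$. So each of the at most $2/\lambda$ epochs contributes at most $5K|\nu|/\lambda$. ∎

### 8.4 An envelope for the remainder

For a family of functions $z=(z_i)$ indexed by the times of an epoch, define
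$$\|z\|_*=\bigl\|\max_i|j_i^{\nu+\kappa}(z_i)|\bigr\|.$$
This is a norm, and it does not increase when each $z_i$ is replaced by $|z_i|$.

**Lemma 8.5.** *Each epoch has functions $Z_i$ with the following properties, where $\Theta_i=h+Z_i+(r+1)\lambda$:*

- *(Smallness) $0\le Z_i\le2(r+1)$ and $\|Z\|_*^2\lesssim\Delta$.*
- *(Envelope) $|f_i|\le\Theta_i$ and $|L_if_i|\le2\nu+2\kappa\Theta_i$.*

*Proof.* All currents in this proof use the mass $\nu+\kappa$.

**Construction and smallness.** Let $y_i=\Gamma_i(\nu-\omega_{i_1})$. Then
$$\Gamma_i\nu=y_i+\lambda P_i\mathbf 1.\tag{8}$$
In particular $|y_i|\le1$. Because $\kappa h_{i_1}=0$, we have $y_{i_1}=h_{i_1}$.

Both $h$ and $h_{i_1}$ vanish on $\operatorname{supp}\kappa$. The orthogonality in Lemma 8.3 therefore gives
$$\|j_{i_1}(y_{i_1})-j_{i_0}(h)\|^2=\Delta.$$
By (6), the current $j_{i_0}(y_{i_0})$ is at least as close to $j_{i_1}(y_{i_1})$ as $j_{i_0}(h)$ is. Lemma 8.2 and the triangle inequality now give
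$$\bigl\|\max_i|j_i(y_i)-j_{i_0}(h)|\bigr\|^2\lesssim\Delta.$$
Thus the family $z_i^0=|y_i-h|$ satisfies $\|z^0\|_*^2\lesssim\Delta$.

For $1\le k\le r$, let $\bar z=\max_iz_i^{k-1}$ and $z_i^k=P_i\bar z$. These functions have the fixed source $\kappa\bar z$, and
$$\|j_{i_1}(z_{i_1}^k)\|^2=\langle\bar z,P_{i_1}\bar z\rangle_\kappa\le\|\bar z\|_\kappa^2\le\|z^{k-1}\|_*^2.$$
By (6) and Lemma 8.2, $\|z^k\|_*\lesssim\|z^{k-1}\|_*$. Every $z_i^k$ takes values in $[0,2]$. So $Z_i=\sum_{k=0}^rz_i^k$ has the smallness property.

**Envelope.** Let $\xi=(L_i+\nu)g_i$, so that $|\xi|\le\nu$. Iterating $g_i=\Gamma_i\xi+P_ig_i$ gives $f_i=\sum_{k=0}^rP_i^k\Gamma_i\xi$. Hence
$$|f_i|\le\sum_{k=0}^rP_i^k\Gamma_i\nu=\mathbf 1-P_i^{r+1}\mathbf 1\le1.$$

By (8), $\Gamma_i\nu\le h+z_i^0+\lambda$. Also $P_ih=0$ and $P_i^kz_i^0\le z_i^k$. So the sum in the last display is at most $\Theta_i$. Finally,
$$L_if_i=\xi-\nu f_i-\kappa f_i+\kappa\sum_{k=0}^{r-1}P_i^k\Gamma_i\xi,$$
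which gives the bound on $|L_if_i|$. ∎

**Lemma 8.6.** *We have*
$$\sum_{i:\,s_i\in U_i}c_i(b_i^Tf_i)^2\lesssim\bigl(1+W(n,q\lambda^{-1/3})+W(n\lambda^{1/4},q)\bigr)|\nu|.$$

*Proof.*

**Lengths.** Let $w_e$ be the maximum of $|\nabla_eh|+|\nabla_eZ_i|$ over all times $i$ at which $e$ is present, where $h$ belongs to the epoch of $i$.

Apply Lemma 8.2 to the whole sequence $j_i^\nu(h_i)$. Each of its terms has squared norm $\nu^Th_i\le|\nu|$, so the coordinatewise maximum has squared norm $\lesssim|\nu|$. Summing Lemma 8.5 over the epochs bounds the contribution of $Z$. Together these give
$$\sum_ec_ew_e^2\lesssim|\nu|.$$

**Amplitude classes.** Group the times with $s_i\in U_i$ by the value $a\in\{\lambda,2\lambda,4\lambda,\dots\}$ for which
$$a\le\lambda+Z_i(s_i)<2a.$$
There are $O(\log N)$ classes, and $a\le2r+3$. Fix a class and use the lengths $\ell_e=2w_e/a$.

For a time $i$ in the class, $h(s_i)=0$, since $U_i\subseteq U_{i_0}$. It follows that
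$$\Theta_i\le(r+3)\,a\,(1+d_i)\ \text{ everywhere},\qquad\lambda+Z_i\ge a/2\ \text{ on }\mathrm{Ball}_i(1).\tag{9}$$
On this ball, $\kappa h=0$ then implies
$$\kappa\Theta_i\le(r+1)\,\kappa\,(\lambda+Z_i)\le2(r+1)\,\kappa\,(\lambda+Z_i)^2/a.$$

By Lemma 8.5, the functions $f_i/(4(r+1)a)$ therefore satisfy the growth and source conditions of Lemma 8.1 with
$$\mu=\nu+\frac\nu a+\frac1{a^2}\sum_{\text{epochs}}\kappa\,\bigl(\lambda+\max_iZ_i\bigr)^2.$$

We have $\sum_{\text{epochs}}\lambda^2|\kappa|\le2|\nu|$ and $\sum_{\text{epochs}}\|Z\|_*^2\lesssim|\nu|$. So $|\mu|+\sum_ec_e\ell_e^2\lesssim|\nu|/a^2$. The factor $a^{-2}$ cancels against the normalization of $f_i$. The class thus contributes $\lesssim(1+W(n',q'))|\nu|$ for any admissible $n'$ and $q'$.

**Small amplitude.** If $a\le\lambda^{1/3}$, then $\mu\ge q\lambda^{-1/3}$. Take $n'=n$ and $q'=q\lambda^{-1/3}$.

**Large amplitude.** If $a>\lambda^{1/3}$, then (9) gives $Z_i\ge a/4$ on $\mathrm{Ball}_i(1)$. On the other hand, $\sum_v\nu(v)Z_i(v)^2\lesssim\Delta\le\lambda|\nu|$. By (5),
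$$|\mathrm{Ball}_i(1)|\lesssim n\lambda/a^2\le n\lambda^{1/3}.$$
For large $N$, the ball therefore has at most $n\lambda^{1/4}$ vertices. Take $n'=n\lambda^{1/4}$ and $q'=q$. ∎

### 8.5 Solving the recurrence

**Proof of Lemma 7.2.** For times with $s_i\notin U_i$, use Lemma 8.3. For the others, use
$$D_i(\nu)^2\le2(b_i^Tf_i)^2+2(b_i^TP_i^{r+1}g_i)^2$$
with Lemmas 8.4 and 8.6. This gives
$$W(n,q)\lesssim W(n,q\lambda^{-1/3})+W(n\lambda^{1/4},q)+\lambda^{-4}W(n/K,q)+K\lambda^{-4}.$$

Unroll the recurrence from $(N,N^{-4})$, stopping at the base cases (4). Along any branch, the first three terms are used at most $15/\delta^2$, $4/\delta^2$ and $1/\delta$ times, respectively. The depth is thus bounded in terms of $\delta$, and
$$W(N,N^{-4})\lesssim\lambda^{-4/\delta}\,K\lambda^{-4}\le N^{9\delta}.$$
Choose $\delta<\epsilon/10$. ∎

This completes the proofs of Theorems 1.3 and 1.1.

## Appendix A: Deferred proof for Section 8

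The proof combines exponential ball carving [B96] with Agmon's decay estimate [A82].

**Proof of Lemma 8.1.** Let $\theta=1/(24\ln N)$ and $\zeta=2400\ln^2N$. Call an edge *long* if $\ell_e>1/\zeta$, and *short* otherwise. Put
$$\mu'(v)=\mu(v)+2\zeta^2\sum_{e\ni v}c_e\ell_e^2.$$
Then $|\mu'|\lesssim|\mu|+\sum_ec_e\ell_e^2$.

**Long edges.** If $e_i$ is long, the growth condition gives $|b_i^Tf_i|\le2+\ell_{e_i}\le3\zeta\ell_{e_i}$. These times contribute $\lesssim\sum_ec_e\ell_e^2$, so we remove them from $I$.

**A partition for all times.** For each $k\in I$, draw an independent exponential radius $x_k$ of rate $3\ln N$. Assign each vertex to the first $k$, if any, for which it lies in $\mathrm{Ball}_k(x_k)$. Call the resulting classes *parts*. With probability at least $1-N^{-2}$, all radii are at most $1$, and then every part has at most $n'$ vertices.

Fix $i\in I$. The first ball that meets $\mathrm{Ball}_i(\theta)$ has index $k\le i$. Distances only grow with time, so $\mathrm{Ball}_i(\theta)$ has diameter at most $2\theta$ at time $k$. By memorylessness, that first ball contains it with probability at least $e^{-6\theta\ln N}=e^{-1/4}$.

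By averaging, we can fix a partition whose parts have size at most $n'$, such that the times whose $\theta$-ball lies inside one part carry at least half of the sum. It suffices to bound the sum over those times.

**Passing to a part.** For each part $X$, form the deletion network consisting of the short edges inside $X$, in their original order. Let $i$ be a time with $\mathrm{Ball}_i(\theta)\subseteq X$. The edge $e_i$ belongs to this network. Let $L'$ be the network's Laplacian just before $e_i$ is deleted, and let $\phi=(L'+\mu')^{-1}b_i$. Then
$$b_i^Tf_i=\phi^T(L'+\mu')f_i.\tag{10}$$
The function $\phi$ is supported on the component of $s_i$ in this network, where $d_i\le N$. We work only on that component.

At a vertex of $\mathrm{Ball}_i(\theta/2)$, we have $|f_i|\le2$, and every incident short edge that is present lies inside $X$. Each incident long edge contributes at most $c_e(3+\ell_e)\le4\zeta^2c_e\ell_e^2$ to $|L_if_i|$. Therefore
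$$|(L'+\mu')f_i|\le4\mu'\quad\text{on }\mathrm{Ball}_i(\theta/2).$$
Elsewhere on the component, $|f_i|\le2N$ and $\mu'\ge N^{-4}$ give $|(L'+\mu')f_i|\le N^7\mu'$.

**Decay.** Let $\sigma=(\zeta d_i-1)_+$ and $\psi=e^\sigma\phi$. The function $\sigma$ vanishes at $s_i$ and $t_i$. Across a present short edge $e=\{x,y\}$, it changes by at most $\zeta\ell_e\le1$. Thus
$$\nabla_e(e^{2\sigma}\phi)\,\nabla_e\phi=(\nabla_e\psi)^2-\bigl(2\cosh(\nabla_e\sigma)-2\bigr)\psi(x)\psi(y)\ge-\zeta^2\ell_e^2\bigl(\psi(x)^2+\psi(y)^2\bigr).$$
Summing over edges and using the definition of $\mu'$,
$$\tfrac12\sum_v\mu'(v)\psi(v)^2\le(e^{2\sigma}\phi)^T(L'+\mu')\phi=b_i^T\phi\le2N^4.$$
Outside $\mathrm{Ball}_i(\theta/2)$, we have $e^\sigma\ge N^{50}/3$. By Cauchy–Schwarz,
$$\sum_{v\notin\mathrm{Ball}_i(\theta/2)}\mu'(v)|\phi(v)|\le6N^{-48}\mu'(X)^{1/2}.$$

**Summing.** Substituting these estimates into (10) gives, for large $N$,
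$$|b_i^Tf_i|\le4\|\mu'\phi\|_1+N^{-40}\mu'(X)^{1/2}.$$
The quantity $\|\mu'\phi\|_1$ is exactly the value of $D$ from Definition 7.1 for the edge $e_i$, in the network on $X$ with mass $\mu'$. Squaring and summing over the times belonging to $X$ gives at most $\bigl(32W(n',q')+1\bigr)\mu'(X)$. The parts are disjoint, so summing over them proves the lemma. ∎
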